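\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathord{\mathbb R}}}
\newcommand{\E}{{\mathord{\mathbb E}}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[trace inequalities and the $k$-plane transform]{Sharp trace inequalities and the $k$-plane transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract:} The conjecture of Baernstein and Loss on the $L^p\to L^q$ norm of the
$k$-plane transform on $\R^n$ is proved, for every $k$, when $1<q\le 1+n/2$ and when $q$ is an
integer. The sharp reverse inequality is found for all $0<q<1$. As a consequence, the trace
inequality of Einav and Loss for $(-\Delta)^\alpha$, with $2\alpha$ an integer, is embedded in a
family of sharp $L^r$ inequalities with explicit optimizers. The main argument uses mass
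transportation and does not rely on Lieb's sharp Hardy-Littlewood-Sobolev inequality.

\section{Introduction}

Extending a theorem of Escobar \cite{escobar}, Einav and Loss \cite{einavloss} found the best
constant in the trace inequality
\begin{equation}\label{el}
\Vert \tau_m u\Vert^2_{L^{\frac{2(n-m)}{n-2\alpha}}(\R^{n-m})}\le C_{m,\alpha,n}\Vert u\Vert_{D_\alpha}^2 \ ,
\qquad 0\le m<2\alpha<n \ .
\end{equation}
Here $\tau_m$ is the restriction from $\R^n$ to $\R^{n-m}$ and
$\Vert u\Vert_{D_\alpha}=\Vert(-\Delta)^{\alpha/2}u\Vert_2$. The trace of every optimizer is a
multiple of
\begin{equation}\label{bubble}
(\gamma^2+|x-x_0|^2)^{-(n-2\alpha)/2}\ ,\qquad \gamma>0\ ,\ x_0\in\R^{n-m}\ .
\end{equation}
Their argument, like Beckner's proof of Escobar's inequality \cite{beckner}, ends with Lieb's sharp
Hardy-Littlewood-Sobolev (HLS) inequality \cite{lieb}, and it is tied to the exponent $2$.

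For first derivatives there is another method, mass transportation. It yields the sharp Sobolev
inequality \cite{cnv} and the sharp trace inequality \cite{nazaret} for $\Vert\nabla u\Vert_p$ with
any $1<p<n$. One would like to have the same for fractional orders: a transportation proof of
(\ref{el}), and a family of sharp inequalities around it with explicit optimizers. The norms
$\Vert(-\Delta)^{\alpha/2}u\Vert_p$ do not seem to lead to such a family, since their optimizers are
known explicitly only for isolated values of $p$.

When $k=2\alpha$ is an integer there is a second candidate, which comes from integrating traces over
all planes. Let $1\le k\le n-1$ and denote by ${\rm d}\theta$ the invariant probability measure on the
$k$--dimensional subspaces $\theta$ of $\R^n$. The affine $k$-planes $y+\theta$, $y\in\theta^\perp$,
carry the measure ${\rm d}\theta\dd y$. The $k$-plane transform and its adjoint are
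$$
T_kf(y+\theta)=\int_\theta f(y+z)\dd z\ ,\qquad T_k^*G(x)=\int G(x+\theta)\dd\theta\ ,
$$
and they satisfy \cite{fuglede}
\begin{equation}\label{fuglede}
T_k^*T_k=\sigma_{n,k}(-\Delta)^{-k/2}\ ,\qquad
\sigma_{n,k}=(4\pi)^{k/2}\frac{\Gamma(n/2)}{\Gamma((n-k)/2)}\ .
\end{equation}
Thus (\ref{el}) with $m=0$ is dual to the case $q=2$ of the inequality
\begin{equation}\label{kplane}
\Vert T_kf\Vert_q\le C\Vert f\Vert_p\ ,\qquad \frac np=k+\frac{n-k}q\ .
\end{equation}
By the work of Oberlin and Stein, Drury and Christ \cite{oberlinstein,drury,christ84}, this holds
for $1\le q\le n+1$. Throughout, $p$ is determined by $q$ as in (\ref{kplane}), and we put
\begin{equation}\label{model}
c=\frac{n}{2(q-1)}\ ,\qquad \eps={\rm sign}(q-1)\ ,\qquad f_q(x)=(1+\eps|x|^2)_+^{-k/2-c}\ .
\end{equation}

In 1997 Baernstein and Loss \cite{baernsteinloss} conjectured that $f_q$ is an optimizer in
(\ref{kplane}) for all $1<q\le n+1$. They proved this for $q=2$, using Lieb's theorem, and for $k=2$
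when $q$ is an integer. The endpoint $q=n+1$, which is projectively invariant, was settled by Christ
\cite{christ14} for $k=n-1$ and by Drouot \cite{drouot} for all $k$. The optimizers at the endpoint
were classified in \cite{christ14,flock}. All these proofs rest on rearrangement inequalities for
multilinear forms and therefore need $q$ to be an integer. To our knowledge no other case has been
established, and in particular no case with non-integer $q$.

\begin{theorem}[Sharp $k$-plane inequality]\label{thm:main}
Let $1\le k\le n-1$. Assume that
\begin{equation}\label{range}
1<q\le 1+\frac n2\qquad\text{or}\qquad q\in\{2,3,\dots,n+1\}\ .
\end{equation}
Then $\Vert T_kf\Vert_q\le C_{n,k,q}\Vert f\Vert_p$ for all $f\in L^p(\R^n)$, where
$$
C_{n,k,q}=\left\{\frac{\Gamma(c)^{1-k/n}\,\Gamma(c+n/2)^{k/n}}{\Gamma(c+k/2)}\right\}^{1-1/q}\ .
$$
There is equality if $f$ is a multiple of
\begin{equation}\label{optimizer}
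(\gamma^2+|x-x_0|^2)^{-\frac k2-\frac n{2(q-1)}}\ ,\qquad \gamma>0\ ,\ x_0\in\R^n\ .
\end{equation}
If $q<1+n/2$ there are no other nonnegative optimizers. For radial $f$ and $n\ge3$ the inequality
holds for every $q>1$.
\end{theorem}

For $q<1$ the inequality changes direction. Lower bounds of this type were found by Bennett and Tao
\cite{bennetttao}, without the best constant. Here our result is complete.

\begin{theorem}[Sharp reverse inequality]\label{thm:reverse}
Let $1\le k\le n-1$ and $0<q<1$. For any measurable $f\ge0$ we have
$\Vert T_kf\Vert_q\ge C_{n,k,q}\Vert f\Vert_p$, where now
$$
C_{n,k,q}=\left\{\frac{\Gamma(1-c)^{1-k/n}\,\Gamma(1-c-n/2)^{k/n}}{\Gamma(1-c-k/2)}\right\}^{1/q-1}\ .
$$
If $\Vert f\Vert_p<\infty$, there is equality if and only if $f$ is a multiple of
$(\gamma^2-|x-x_0|^2)_+^{\frac n{2(1-q)}-\frac k2}$ for some $\gamma>0$ and $x_0\in\R^n$.
\end{theorem}

We return to traces. Let $2\alpha=k$, let $q$ satisfy (\ref{range}) and let $r=q/(q-1)$. Define
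$D_{\alpha,r}(\R^n)$ to be the space of functions $u=T_k^*G$ with $G\in L^r$, endowed with the norm
$$
\Vert u\Vert_{\alpha,r}=\inf\{\Vert G\Vert_r: T_k^*G=u\}\ .
$$
By (\ref{fuglede}), $D_{\alpha,2}=D_\alpha$ and
$\Vert u\Vert_{D_\alpha}^2=\sigma_{n,k}\Vert u\Vert_{\alpha,2}^2$. For $0\le m<k$, almost every
$\theta$ meets $\R^{n-m}$ in a subspace $\theta'$ of dimension $k-m$. We denote by $J(\theta)$ the
factor by which the orthogonal projection from $\theta^\perp$ into $\R^{n-m}$ multiplies
$(n-k)$--dimensional volume.

\begin{theorem}[$L^r$ trace inequality]\label{thm:trace}
Let $0\le m<k=2\alpha<n$ be integers. Assume that $q=r/(r-1)$ satisfies (\ref{range}) with $n-m$ in
place of $n$ and, if $m\ge1$, that $q<k-m+2$. For any $u\in D_{\alpha,r}(\R^n)$
\begin{equation}\label{lrtrace}
\Vert\tau_mu\Vert_{L^{\frac{(n-m)r}{n-2\alpha}}(\R^{n-m})}\le K^{1/q}\,C_{n-m,k-m,q}\,\Vert u\Vert_{\alpha,r}\ ,
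\end{equation}
where $K=1$ for $m=0$ and otherwise
$$
K=\prod_{l=k+1}^n\frac{\Gamma(\frac{l-m+1-q}2)\,\Gamma(\frac l2)}{\Gamma(\frac{l-m}2)\,\Gamma(\frac{l+1-q}2)}\ .
$$
There is equality for $u=T_k^*G$ with
\begin{equation}\label{traceopt}
G(x+\theta)=J(\theta)^{1-q}\left(\gamma^2+{\rm dist}(x_0,x+\theta')^2\right)^{-(n-m)/2}\ ,\qquad x\in\R^{n-m}\ ,
\end{equation}
and the trace of this function is a multiple of (\ref{bubble}) for every $r$. If $q<1+(n-m)/2$, the
multiples of these functions are the only optimizers.
\end{theorem}

For $r=2$ the product $K$ telescopes, and (\ref{lrtrace}) becomes (\ref{el}) with the constant of
\cite{einavloss}. In particular we obtain a transportation proof of (\ref{el}) for integer $2\alpha$,
and of Lieb's inequality for the kernels $|x-y|^{-\lambda}$ with integer $\lambda$. The conjecture of
Baernstein and Loss is not settled in full: for non-radial functions and non-integer $q$ between
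$1+n/2$ and $n+1$ it remains open.

The use of Brenier's map together with a determinant inequality follows Barthe \cite{barthe} and
Cordero-Erausquin, Nazaret and Villani \cite{cnv}; see also Serre \cite{serre}. The point here is that
the restrictions of one convex potential supply a weight on every $k$-plane at once, and that the
average of these weights over the planes through a point is controlled by the Monge-Amp\`ere
equation. The remaining integer exponents are treated with Christ's rearrangement inequality and a
one-dimensional inequality for the Dirichlet distribution.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:reverse}}

For $1\le j\le n$ let $\varrho_j(\xi)=(1-\eps|\xi|^2)^{c-1}$ on the set
$\{\xi\in\R^j:\eps|\xi|^2<1\}$, and let $\varrho_j=0$ elsewhere. Beta integrals show that
$$
\omega_j:=\int_{\R^j}\varrho_j\dd\xi=\int_{\R^j}(1+\eps|x|^2)_+^{-j/2-c}\dd x
=\pi^{j/2}\begin{cases}\Gamma(c)/\Gamma(c+j/2) & q>1\ ,\\
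\Gamma(1-c-j/2)/\Gamma(1-c)& q<1\ .\end{cases}
$$
We have $p(k/2+c)=qc=n/2+c$ and $T_kf_q(y+\theta)=\omega_k(1+\eps|y|^2)_+^{-c}$. Hence
\begin{equation}\label{values}
\Vert f_q\Vert_p^p=\omega_n\ ,\qquad \Vert T_kf_q\Vert_q^q=\omega_k^{q-1}\omega_n\ .
\end{equation}
Since
\begin{equation}\label{pq}
q=p+\frac kn\,p(q-1)\ ,
\end{equation}
it follows that $\Vert T_kf_q\Vert_q/\Vert f_q\Vert_p=(\omega_k\omega_n^{-k/n})^{1-1/q}=C_{n,k,q}$.
This quotient is invariant under translations and dilations, so all the functions listed in
Theorems \ref{thm:main} and \ref{thm:reverse} give equality.

For a positive definite matrix $A$ we write $A_\theta$ for the restriction of its quadratic form to
$\theta$. The orthogonal projection onto $\theta$ is denoted by $P_\theta$. The first formula below is
due to Furstenberg and Tzkoni \cite{furstenberg}.

\begin{theorem}[Determinant inequality]\label{thm:det}
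For positive definite $n\times n$ matrices $A$ and $B$
\begin{equation}\label{ft}
\int(\det A_\theta)^{-n/2}\dd\theta=(\det A)^{-k/2}\ ,
\end{equation}
and for $0\le t\le1$
\begin{equation}\label{det}
\int\left[(\det A_\theta)^{t}(\det B_\theta)^{1-t}\right]^{-n/2}\dd\theta\le
\left[(\det A)^{t}(\det B)^{1-t}\right]^{-k/2}\ .
\end{equation}
For $t<0$ the inequality is reversed. If $t\ne0,1$, there is equality only if $A$ is a multiple of $B$.
\end{theorem}
\begin{proof}
The linear Blaschke-Petkantschin formula \cite[Theorem 7.2.1]{schneiderweil} gives
$$
\int_{(\R^n)^k}e^{-\sum x_i\cdot Ax_i}\dd x
=C\int\!\!\int_{\theta^k}e^{-\sum x_i\cdot Ax_i}|\det(x_1,\dots,x_k)|^{n-k}\dd x\dd\theta\ .
$$
The left side is a constant times $(\det A)^{-k/2}$. The substitution $x_i\to A_\theta^{-1/2}x_i$
shows that the inner integral on the right is a constant times $(\det A_\theta)^{-n/2}$. Taking $A=I$
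fixes the constant, and (\ref{ft}) follows. H\"older's inequality, which is reversed for $t<0$, yields
(\ref{det}). Equality for $t\ne0,1$ forces $\det A_\theta/\det B_\theta$ to be constant. Then all
products of $k$ eigenvalues of $B^{-1}A$ coincide, and since $1\le k\le n-1$ so do the eigenvalues.
\end{proof}

\begin{theorem}[Transport inequality]\label{thm:transport}
Let $f\ge0$ and $\int f^p\dd x=\omega_n$. Then
$\Vert T_kf\Vert_q^q\le\omega_k^{q-1}\omega_n$ if $1<q\le1+n/2$, and
$\Vert T_kf\Vert_q^q\ge\omega_k^{q-1}\omega_n$ if $0<q<1$.
\end{theorem}
\begin{proof}
By the theorem of Brenier and McCann \cite{brenier,mccann95} there is a convex function $\phi$ whose
gradient pushes $f^p\dd x$ forward to $\varrho_n\dd\xi$. At almost every point of its domain, $\phi$
has a gradient $\xi(x)$ and a Hessian $A(x)$ in the sense of Alexandrov, meaning that
$\partial\phi(x')=\xi(x)+A(x)(x'-x)+o(|x'-x|)$ as $x'\to x$ \cite[Theorem 14.25]{villani}. Moreover,
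by \cite[Theorem 4.4]{mccann97},
\begin{equation}\label{ma}
f(x)^p=\varrho_n(\xi(x))\det A(x)
\end{equation}
almost everywhere on $\{f>0\}$. Let $E$ be a Borel set of full measure in $\{f>0\}$ on which all this
holds. On $E$ the matrices $A$ and
$$
B=I-\eps\,\xi\otimes\xi
$$
are positive definite. We have $\det B=1-\eps|\xi|^2$ and $\det B_\theta=1-\eps|P_\theta\xi|^2$. For
$x\in E$ define
$$
N(x,\theta)=\omega_k^{-1}\varrho_k(P_\theta\xi)\det A_\theta
=\omega_k^{-1}(\det B_\theta)^{c-1}\det A_\theta>0\ .
$$

Fix a plane $\Pi=y+\theta$. The restriction of $\phi$ to $\Pi$ is convex. At the points of
$\Pi\cap E$ its gradient is $P_\theta\xi$ and its Hessian is $A_\theta>0$. The map
$x\mapsto P_\theta\xi(x)$ is injective on $\Pi\cap E$, because otherwise $\phi$ would be affine on a
segment ending at a point of $E$. The area formula therefore gives
\begin{equation}\label{mass}
\int_{\Pi\cap E}N(x,\theta)\dd x\le\omega_k^{-1}\int_{\R^k}\varrho_k\dd\xi=1\ .
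\end{equation}
For almost every $\Pi$ we have $T_kf(\Pi)=\int_{\Pi\cap E}f$. If $q>1$, H\"older's inequality and
(\ref{mass}) imply
\begin{equation}\label{onplane}
\big(T_kf(\Pi)\big)^q\le\int_{\Pi\cap E}f^q\,N^{1-q}\dd x\ .
\end{equation}
If $q<1$ they imply the opposite inequality.

Put $t=1/c$. Then $q-1=tn/2$ and $(c-1)(q-1)=(1-t)n/2$, so that
$$
N^{1-q}=\omega_k^{q-1}\left[(\det A_\theta)^{t}(\det B_\theta)^{1-t}\right]^{-n/2}\ .
$$
The range $1<q\le1+n/2$ corresponds to $0<t\le1$. In this case (\ref{det}) and (\ref{ma}) yield
\begin{equation}\label{onpencil}
\int N(x,\theta)^{1-q}\dd\theta\le\omega_k^{q-1}\left[\det A\,(\det B)^{c-1}\right]^{-tk/2}
=\omega_k^{q-1}f(x)^{-kp(q-1)/n}\ .
\end{equation}
For $q<1$ we have $t<0$, and the inequality is reversed. Integrate (\ref{onplane}) over all planes and
use Fubini's theorem, (\ref{onpencil}) and (\ref{pq}). For $q>1$ the result is
$$
\Vert T_kf\Vert_q^q\le\int_Ef^q\int N^{1-q}\dd\theta\dd x\le\omega_k^{q-1}\int_Ef^p\dd x
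=\omega_k^{q-1}\omega_n\ .
$$
For $q<1$ both inequalities are reversed.
\end{proof}

The potential $\phi$ is not known in advance to be smooth. To find the cases of equality we obtain the
necessary regularity from an algebraic relation between pairs of points.

\begin{theorem}[Cases of equality]\label{thm:equality}
Suppose that $q<1+n/2$ and that there is equality in Theorem \ref{thm:transport}. Then
$f(x)=\mu^{n/p}f_q(\mu(x-x_0))$ almost everywhere, for some $\mu>0$ and $x_0\in\R^n$.
\end{theorem}
\begin{proof}
Since $t\ne0,1$, equality in (\ref{onpencil}) shows that $A=\lambda(x)B$ almost everywhere on $E$, with
$\lambda>0$. Equality in (\ref{onplane}) shows that $N(x,\theta)=f(x)/T_kf(x+\theta)$ for almost every
$x\in E$ and $\theta$. Together these give
\begin{equation}\label{pencil}
\big(T_kf(x+\theta)\big)^{-1/c}=\nu(x)\left(1-\eps|P_\theta\xi(x)|^2\right)
\end{equation}
with a positive function $\nu$.

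The left side of (\ref{pencil}) depends only on the plane. Hence, for almost every pair $x,x'\in E$,
the right sides at $x$ and $x'$ agree for almost every $\theta$ that contains $e=(x-x')/|x-x'|$. The
average of $|P_\theta\xi|^2$ over these $\theta$ is $\kappa(\xi\cdot e)^2+(1-\kappa)|\xi|^2$, where
$\kappa=(n-k)/(n-1)$. Therefore the matrix
$$
H=\nu\left[\big(1-\eps(1-\kappa)|\xi|^2\big)I-\eps\kappa\,\xi\otimes\xi\right]
$$
satisfies
$$
(x-x')\cdot H(x)(x-x')=(x-x')\cdot H(x')(x-x')
$$
for almost all $x,x'\in E$. Fix $n(n+1)/2$ generic points $x'$ in $E$. For almost every $x$ the
corresponding matrices $(x-x')\otimes(x-x')$ span the symmetric matrices. By Cramer's rule, $H$
coincides almost everywhere on $E$ with a rational function of $x$.

The push-forward of $f^p\dd x$ is absolutely continuous, so $\xi\ne0$ almost everywhere on $E$. At such
a point $\xi$ is an eigenvector of $H$ with a simple eigenvalue. This eigenvalue is the smallest if
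$\eps=1$ and the largest if $\eps=-1$. Its ratio to the other eigenvalue is
$(1-\eps|\xi|^2)/(1-\eps(1-\kappa)|\xi|^2)$, an invertible M\"obius function of $|\xi|^2$. Thus,
locally and up to sign, $\xi$ is a real analytic function of $H$. It follows that $E$ is, up to a null
set, a countable union of sets $E_j$ of positive measure, on each of which
$$
\zeta=\xi/\sqrt{1-\eps|\xi|^2}
$$
coincides with a real analytic vector field $\zeta_j$ defined on a ball containing $E_j$.

At the density points of $E_j$ the chain rule gives
$$
D\zeta_j=(\det B)^{-1/2}B^{-1}A=\lambda(\det B)^{-1/2}I\ .
$$
By analyticity $D\zeta_j$ is a multiple of the identity in the whole ball. As $n\ge2$, equality of mixed
derivatives shows that the multiple is constant. Hence $\zeta_j=\mu_j(x-x_j)$ with $\mu_j>0$. On $E_j$
the matrix $H$ is proportional to
$$
(1+\eps\kappa|\zeta_j|^2)I-\eps\kappa\,\zeta_j\otimes\zeta_j\ .
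$$
Since $H$ is rational, these polynomial matrices are proportional to each other everywhere. The point
$x_j$ is the only one at which the $j$-th matrix is scalar, and $\mu_j$ is then determined by the ratio
of its eigenvalues. Thus $\mu_j=\mu$ and $x_j=x_0$ do not depend on $j$.

We conclude that $\det B=(1+\eps\mu^2|x-x_0|^2)^{-1}$ and $A=\mu(\det B)^{1/2}B$ almost everywhere on
$E$. By (\ref{ma}), $f^p=\mu^nf_q(\mu(x-x_0))^p$ there. Both sides have integral $\omega_n$ over
$\R^n$ and $f$ vanishes almost everywhere outside $E$, so they agree almost everywhere.
\end{proof}

For $q>1+n/2$ we have $t>1$, and (\ref{det}) points in the wrong direction. If $q$ is an integer, the
problem can still be reduced to radial functions. This is due to Christ \cite{christ84}, see also
\cite{baernsteinloss}. We include the short argument.

\begin{theorem}[Rearrangement]\label{thm:rearr}
Let $q\in\{2,\dots,n+1\}$ and let $f^*$ be the symmetric decreasing rearrangement of
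$f\in L^p(\R^n)$, $f\ge0$. Then $\Vert T_kf\Vert_q\le\Vert T_kf^*\Vert_q$.
\end{theorem}
\begin{proof}
Almost every $k$-plane is a graph $\{(y+z,\,b+v\cdot z):z\in\eta\}$ over a $k$-plane $y+\eta$ in
$\R^{n-1}$, with $b\in\R$ and $v\in\eta$. In these coordinates the measure on planes is a constant
times $(1+|v|^2)^{-(n+1)/2}\dd v\dd b\dd y\dd\eta$, and the area element on the plane is
$(1+|v|^2)^{1/2}\dd z$. Hence $\Vert T_kf\Vert_q^q$ is an integral, over $\eta$, $y$ and
$z_1,\dots,z_q\in\eta$, of
$$
\int\!\!\int\prod_{i=1}^qf(y+z_i,\,b+v\cdot z_i)\,(1+|v|^2)^{(q-n-1)/2}\dd v\dd b\ .
$$
Since $q\le n+1$, the weight is a positive superposition of characteristic functions of centered
balls, or is constant. A centered ball is an intersection of symmetric slabs. By the inequality of
Brascamp, Lieb and Luttinger \cite{bll}, the integral does not decrease under Steiner symmetrization
of $f$ in the last variable. The same is true for any other direction.

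Suitable iterated Steiner symmetrizations converge to $f^*$ in $L^1$ \cite{burchardfortier}. For
functions with a common bound and supported in a common ball, $\Vert T_kf\Vert_q$ is continuous under
$L^1$ convergence. This proves the theorem for bounded $f$ of compact support. The general case follows
by monotone convergence.
\end{proof}

The radial problem is a statement about three real parameters $a,b,c>0$. Let $(Y,X)$ be random variables
with joint density proportional to
$$
Y^{a-1}(X-Y)^{b-1}(1-X)^{c-1}\ ,\qquad 0<Y<X<1\ .
$$
The conditional expectations $Rh(Y)=\E[h(X)|Y]$ and $R^*g(X)=\E[g(Y)|X]$ are given by
$$
Rh(Y)=\E\,h(1-s(1-Y))\ ,\qquad R^*g(X)=\E\,g(tX)\ ,
$$
where $s$ and $t$ have the distributions ${\rm Beta}(c,b)$ and ${\rm Beta}(a,b)$. For $U,V>0$ the
substitution $t'=tU/(tU+(1-t)V)$ gives
\begin{equation}\label{beta}
\frac{t^{a-1}(1-t)^{b-1}\dd t}{(tU+(1-t)V)^{a+b}}=U^{-a}V^{-b}\,t'^{\,a-1}(1-t')^{b-1}\dd t'\ .
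\end{equation}
In particular, $\E(tU+(1-t)V)^{-a-b}=U^{-a}V^{-b}$. The same holds for $s$, with $c$ in place of $a$.

\begin{theorem}[Dirichlet inequality]\label{thm:dirichlet}
Let $\max\{a,b,c\}\ge1$, $p=\frac{a+b+c}{b+c}$ and $q=\frac{a+b+c}{c}$. Then
$$
\big(\E|Rh(Y)|^q\big)^{1/q}\le\big(\E|h(X)|^p\big)^{1/p}\ .
$$
\end{theorem}
\begin{proof}
By density we may assume that $h$ is positive and continuously differentiable on $[0,1]$. All norms
below refer to the laws of $X$ and $Y$.

{\it The case $c\ge1$.} This is the radial form of Theorem \ref{thm:transport}. Let $\Vert h\Vert_p=1$
and define the increasing bijection $S$ of $[0,1]$ by
$$
S'S^{a+b-1}(1-S)^{c-1}=h^pX^{a+b-1}(1-X)^{c-1}\ .
$$
Given $Y$, the variable $Z_0=(X-Y)/(1-Y)$ has the distribution ${\rm Beta}(b,c)$, and $Z=Z_0S(X)/X$
increases from $0$ to $1$ as $X$ runs from $Y$ to $1$. Hence
$$
N=\Big(\frac Z{Z_0}\Big)^{b-1}\frac{{\rm d}Z}{{\rm d}Z_0}\Big(\frac{1-Z}{1-Z_0}\Big)^{c-1}
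$$
satisfies $\E[N|Y]=1$, and H\"older's inequality gives $(Rh)^q\le\E[h^qN^{1-q}|Y]$. In terms of $t=Y/X$,
$$
N=\Big(\frac SX\Big)^{b-1}\Big(t\,\frac SX+(1-t)S'\Big)\Big(t+(1-t)\frac{1-S}{1-X}\Big)^{c-1}\ .
$$
Recall that $q-1=(a+b)/c$. H\"older's inequality with weights $1/c$ and $1-1/c$, and (\ref{beta}), yield
$$
\E[N^{1-q}|X]\le\left[\Big(\frac SX\Big)^{a+b-1}S'\Big(\frac{1-S}{1-X}\Big)^{c-1}\right]^{-b/c}=h^{-pb/c}\ .
$$
Since $q-pb/c=p$, we get $\Vert Rh\Vert_q^q\le\Vert h\Vert_p^p=1$.

{\it The case $a\ge1$.} The assertion is equivalent to
$$
\E[g(Y)h(X)]\le\Vert g\Vert_{\frac{a+b+c}{a+b}}\Vert h\Vert_{\frac{a+b+c}{b+c}}\qquad\text{for all } g,h\ge0\ .
$$
The substitution $(Y,X)\to(1-X,1-Y)$ interchanges $a$ with $c$ and $g$ with $h$. This reduces the claim
to the first case.

{\it The case $b\ge1$.} We iterate the Euler-Lagrange map and keep track of monotone ratios. This is an
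idea from total positivity; it was applied to the HLS inequality in \cite{lu}. Fix $0<\delta<1$, define
$\tilde p>p$ by $\tilde p-1=(p-1)/\delta$, and put
$$
\mathcal Th=\left(R^*(Rh)^{q-1}\right)^{1/(\tilde p-1)}\ .
$$
This map preserves positive $C^1$ functions on $[0,1]$. With $g=(Rh)^{q-1}$, H\"older's inequality gives
$$
\frac{\Vert Rh\Vert_q}{\Vert h\Vert_{\tilde p}}\le\frac{\Vert R^*g\Vert_{\tilde p'}}{\Vert g\Vert_{q'}}
\le\frac{\Vert R\,\mathcal Th\Vert_q}{\Vert\mathcal Th\Vert_{\tilde p}}\ .
$$
We shall show that $\max\mathcal T^jh/\min\mathcal T^jh\to1$ as $j\to\infty$. This implies
$\Vert Rh\Vert_q\le\Vert h\Vert_{\tilde p}$, and letting $\delta\to1$ finishes the proof.

Let $\ell$ be affine and positive on $[0,1]$, and let $\psi=\ell^{b+c}h$. By (\ref{beta}),
$$
\ell(Y)^cRh(Y)=\ell(1)^{-b}\,\E\,\psi(X')\ ,\qquad\text{where}\quad
\frac{1-X'}{\ell(X')}=s'\,\frac{1-Y}{\ell(Y)}
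$$
and $s'$ has the distribution ${\rm Beta}(c,b)$. For fixed $s'$, the point $X'$ increases with $Y$. So if
$\ell^{b+c}h$ is monotone, then $\ell^cRh$ is monotone in the same direction. In the same way, using the
relation $Y'/\ell(Y')=t'X/\ell(X)$, monotonicity of $\ell^{a+b}g$ passes to $\ell^aR^*g$. This second
statement is also valid on $[0,1)$ for $\ell=1-X$. Since $(q-1)c=a+b$ and $a/(p-1)=b+c$, monotonicity of
$\ell^{b+c}h$ passes to $\ell^{\delta(b+c)}\mathcal Th$.

For $\mu>0$ let $\mathcal C_\mu$ be the set of positive $h$ such that $(1+\mu X)^{b+c}h$ is nondecreasing
and $(1+\mu(1-X))^{b+c}h$ is nonincreasing. The function $(1+\delta\mu X)(1+\mu X)^{-\delta}$ is
nondecreasing. Therefore $\mathcal T$ maps $\mathcal C_\mu$ into $\mathcal C_{\delta\mu}$. On
$\mathcal C_\mu$ we have $\max h/\min h\le(1+\mu)^{b+c}$. It remains only to show that $h_1=\mathcal Th$
lies in some $\mathcal C_\mu$.

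Because $b\ge1$, the function
$$
X^aR^*g(X)=C\int_0^Xg(Y)\,Y^{a-1}(1-Y/X)^{b-1}\dd Y
$$
is nondecreasing. Likewise $(1-Y)^cRh(Y)$ is nonincreasing, and by the above so is $(1-X)^aR^*g(X)$. Thus
$$
-\frac{\delta(b+c)}X\le\frac{h_1'}{h_1}\le\frac{\delta(b+c)}{1-X}\ .
$$
As $\delta<1$ and $h_1'/h_1$ is bounded, for large $\mu$ this ratio lies between $-(b+c)/(\mu^{-1}+X)$ and
$(b+c)/(\mu^{-1}+1-X)$. That is, $h_1\in\mathcal C_\mu$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:reverse}]
Since $|T_kf|\le T_k|f|$, we may assume $f\ge0$. For $q\le1+n/2$ the inequalities and the cases of
equality follow from (\ref{values}) and Theorems \ref{thm:transport} and \ref{thm:equality}. If $q<1$
and $\Vert f\Vert_p=\infty$, apply the inequality to truncations of $f$.

Now let $q>1$ and let $f$ be radial. Write $f=f_q\,h(X)$, and put
$$
X=\frac{|x|^2}{1+|x|^2}\ ,\qquad Y=\frac{|y|^2}{1+|y|^2}\ ,\qquad a=\frac{n-k}2\ ,\qquad b=\frac k2\ ,
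$$
with $c$ as in (\ref{model}). The exponents $p$ and $q$ are then those of Theorem \ref{thm:dirichlet}.
The substitution $z\to(1+|y|^2)^{1/2}z$ on the plane $y+\theta$ gives $T_kf=(T_kf_q)\,Rh(Y)$. Under the
normalized measure $f_q^p\dd x$ the variable $X$ has the distribution ${\rm Beta}(a+b,c)$. Under the
normalized measure $(T_kf_q)^q\dd y$ the variable $Y$ has the distribution ${\rm Beta}(a,b+c)$. Hence
$$
\frac{\Vert T_kf\Vert_q}{\Vert f\Vert_p}=C_{n,k,q}\,\frac{\Vert Rh\Vert_q}{\Vert h\Vert_p}\ .
$$
If $n\ge3$ then $\max\{a,b\}\ge1$, and Theorem \ref{thm:dirichlet} proves the inequality for radial $f$.
Together with Theorem \ref{thm:rearr} this covers all integers $q\le n+1$. For $n=2$ the only remaining
exponent is the endpoint $q=3$, which is the theorem of \cite{christ14}.
\end{proof}

\section{Proof of Theorem \ref{thm:trace}}

As in \cite{einavloss}, we first compute the norm of the trace operator and then apply the sharp
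inequality in the lower dimension. Write $T$ for the $(k-m)$-plane transform in $\R^{n-m}$ and put
$p'=(n-m)r/(n-k)$. This is the exponent dual to $p$ in that dimension. The dual form of Theorem
\ref{thm:main} is
\begin{equation}\label{dual}
\Vert T^*F\Vert_{p'}\le C_{n-m,k-m,q}\Vert F\Vert_r\ .
\end{equation}

\begin{theorem}[Norm of the trace]\label{thm:norm}
Under the assumptions of Theorem \ref{thm:trace}, for each $G\in L^r$ there is a function $F$ on the
$(k-m)$-planes of $\R^{n-m}$ such that $\tau_mT_k^*G=T^*F$ and
\begin{equation}\label{norm}
\Vert F\Vert_r\le K^{1/q}\Vert G\Vert_r\ .
\end{equation}
There is equality if and only if $G(x+\theta)=K^{-1}J(\theta)^{1-q}F(x+\theta')$ for almost every
$x\in\R^{n-m}$ and $\theta$. Every $F\in L^r$ arises from such a $G$. Thus $\tau_m$ maps
$D_{\alpha,r}(\R^n)$ onto $D_{\alpha-m/2,r}(\R^{n-m})$ with norm $K^{1/q}$.
\end{theorem}
\begin{proof}
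There is nothing to prove for $m=0$. For $m\ge1$ we regard $\theta$ as a random subspace. By invariance
under $O(n-m)$, the subspace $\theta'$ is uniformly distributed and independent of $J$.

We first show that $\E J^{1-q}=K$. Let $M$ be an $n\times(n-k)$ matrix with independent standard Gaussian
entries, and let $M_0$ consist of its first $n-m$ rows. The span of the columns of $M$ is distributed as
$\theta^\perp$ and is independent of $M^{\rm t}M$. Moreover,
$\det(M_0^{\rm t}M_0)=J^2\det(M^{\rm t}M)$. By Gram-Schmidt orthogonalization, $\det(M^{\rm t}M)$ is a
product of independent $\chi^2$ variables with $l=k+1,\dots,n$ degrees of freedom. For
$\det(M_0^{\rm t}M_0)$ the degrees are $l-m$. Comparing the moments of order $(1-q)/2$, which are finite
because $q<k-m+2$, gives $\E J^{1-q}=K$.

For $y$ in the orthogonal complement of $\theta'$ in $\R^{n-m}$ define
$$
F(y+\theta')=\E\left[G(y+\theta)\,|\,\theta'\right]\ .
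$$
Then $T_k^*G=T^*F$ on $\R^{n-m}$. Since $q/r=q-1$, H\"older's inequality gives
$$
|F(y+\theta')|^r\le K^{r/q}\,\E\left[J\,|G(y+\theta)|^r\,|\,\theta'\right]\ .
$$
The map $y\mapsto P_{\theta^\perp}y$ is adjoint to the projection that defines $J$, so it is a bijection
onto $\theta^\perp$ with Jacobian $J$. Integrating over $y$ and $\theta'$ yields (\ref{norm}). The cases of
equality are those of H\"older's inequality. The same argument applied to $|G|$, together with
(\ref{dual}), shows that all the integrals converge absolutely almost everywhere.

Finally, the trace depends only on $u=T_k^*G$ and not on the choice of $G$. Translations act continuously
on $L^r$. By (\ref{norm}) and (\ref{dual}), the restrictions of $T_k^*G$ to the translates of $\R^{n-m}$
therefore vary continuously in $L^{p'}$. If $u=0$ almost everywhere, then almost all of these restrictions
vanish, and hence all of them do.
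\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
The inequality follows from (\ref{norm}) and (\ref{dual}). There is equality in (\ref{dual}) if
$F=(Tf)^{q-1}$ with $f$ an optimizer of the form (\ref{optimizer}) in $\R^{n-m}$. Such an $F$ is a
multiple of
\begin{equation}\label{dualopt}
\left(\gamma^2+{\rm dist}(x_0,x+\theta')^2\right)^{-(n-m)/2}\ .
\end{equation}
Theorem \ref{thm:norm} then shows that (\ref{traceopt}) gives equality in (\ref{lrtrace}). To compute the
trace, apply (\ref{ft}) in $\R^{n-m}$ to the $(n-k)$--dimensional complements of $\theta'$, with
$A=I+\gamma^{-2}(x-x_0)\otimes(x-x_0)$. The result is a multiple of (\ref{bubble}).

Conversely, let $q<1+(n-m)/2$ and let $u\ne0$ be an optimizer. By reflexivity the infimum defining
$\Vert u\Vert_{\alpha,r}$ is attained at some $G$. There must be equality in (\ref{norm}) and in
(\ref{dual}). Then $|F|$ is also optimal in (\ref{dual}). By the cases of equality in H\"older's
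inequality, $f=(T^*|F|)^{p'-1}$ is an optimizer in Theorem \ref{thm:main} and $|F|$ is a multiple of
$(Tf)^{q-1}$. So $|F|$ is a multiple of (\ref{dualopt}).

Moreover $|T^*F|=T^*|F|$ almost everywhere. Hence, for almost every $x$, the phase of $F$ on almost every
plane through $x$ equals the phase of $T^*F(x)$. Almost every pair of points is joined by such a plane, so
the phase is constant. By Theorem \ref{thm:norm}, $G$ is a multiple of (\ref{traceopt}).
\end{proof}

\end{document}
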